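\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\fr}{fr}

\title{$\Delta$-Modular Integer Programming is Solvable\\ in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An integer program with constraints $Ax=b$, $l\le x\le u$, $x\in\Z^n$ is $\Delta$-modular if the maximal subdeterminants of $A$ are at most $\Delta$ in absolute value. It is a central open question whether these programs can be solved in polynomial time for fixed $\Delta$. For $\Delta\ge3$, progress has been confined to special matrices, and no general algorithm was known to beat the time $2^{\O(n)}$ that suffices for arbitrary integer programs. We give a deterministic algorithm that solves every $\Delta$-modular integer program exactly in time $2^{\O(\Delta n^{1-\eps})}$ times a polynomial in the input length, where $\eps>0$ is an absolute constant. The objective, the right-hand side and the bounds are arbitrary, and the matrix need not be sparse.
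The algorithm rests on a dichotomy. Either fixing $n^{1-\Omega(1)}$ variables lowers the largest subdeterminant, suitably normalized, or one can set aside $n^{1-\Omega(1)}$ variables that absorb the error of rounding the remaining ones.
\end{abstract}

\section{Introduction}

An integer program (IP) in standard form is a problem
\begin{equation}\label{eq:ip}
\min\{c^\top x\mid Ax=b,\ l\le x\le u,\ x\in\Z^n\}
\end{equation}
with integer data. We allow infinite bounds. The problem is NP-hard, and much of its theory asks which restrictions on $A$ make it easier. Three restrictions have received the most attention: few variables, block structure, and small subdeterminants. Kouteck\'y, Lassota, and Ligthart~\cite{KLL} named one leading open question for each of them, and two of these have now been answered. IPs with 4-block structure are fixed-parameter tractable~\cite{KLL}, and IPs in $n$ variables can be solved in time $2^{\O(n)}$~\cite{Luo}. (We omit factors polynomial in the input length throughout.)

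This paper is about the third question. A matrix of rank $r$ is \emph{$\Delta$-modular} if all its $r\times r$ subdeterminants have absolute value at most $\Delta$. It is \emph{totally $\Delta$-modular} if this holds for subdeterminants of every size. Shevchenko~\cite{Shevchenko} conjectured that IPs with bounded subdeterminants can be solved in polynomial time. This is true for $\Delta=1$~\cite{HK} and $\Delta=2$~\cite{AWZ}, and open for every $\Delta\ge3$~\cite{Fiorini26}. To our knowledge, it was not even known whether total $3$-modularity permits any running time $2^{o(n)}$.

\subsection*{Our contribution}

We show that bounded subdeterminants alone give a subexponential algorithm.

We think of the columns of $A$ as a finite family of rational vectors $(a_e)_{e\in X}$. For $Y\subseteq X$, let $\Z Y$ and $\R Y$ be the integer and the real span of the vectors in $Y$, and put
\[
i(Y)=[\Z X\cap\R Y:\Z Y],\qquad \delta(X)=\max_{Y\subseteq X}i(Y).
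\]
The columns of a $\Delta$-modular matrix satisfy $\delta(X)\le\Delta$. Let $\ker X=\{x\in\R^X:Ax=0\}$. For $E,S\subseteq X$, let $E\ominus S$ be the union of the supports of all nonnegative vectors of $\ker X$ that are supported in $E\setminus S$. These are the variables of $E$ that can still be increased from $0$ after $S$ and all variables outside $E$ have been fixed to $0$.

Our structural result is the following. Put $\eps_0=1/(20\cdot2000^5)$.

\begin{restatable}{lemma}{absorption}\label{lem:absorption}
Let $|X|\le n$, $\delta(X)\le\Delta$ and $L\subseteq X$. Let $K$ be an integer with $\max\{100,\Delta,\ln n\}\le K\le n^{\eps_0}$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a set $S$ with $|S|\le n/K$ and $\delta(L\ominus S)<\delta(X)$.
\item[(b)] There is a set $R$ with $|R|\le n/K$ and the following property. Let $u\in\Z_{\ge1}^X$, let $c\in\R^X$ satisfy $|c_e|\le1$ for $e\in L$, and let $x\in\ker X$ satisfy $0\le x\le u$ and $x_R=0$. Then there is an integer vector $z\in\ker X$ with $0\le z\le u$ and
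$c^\top z\le\frac12c^\top x+\frac n{4K}$.
\end{enumerate}
\end{restatable}

We apply the lemma with an optimal solution moved to the origin and with $L$ the set of variables of small reduced cost. Case (b) then contradicts optimality, and case (a) tells us that a small guess lowers $\delta$. This gives the main theorem.

\begin{restatable}{theorem}{main}\label{thm:main}
There is an absolute constant $\eps>0$ and a deterministic algorithm that, given $\Delta$ and an IP \eqref{eq:ip} with a $\Delta$-modular matrix $A$, solves the IP in time $2^{\O(\Delta n^{1-\eps})}$ times a polynomial in the input length.
\end{restatable}

The algorithm returns an optimal solution or reports that the IP is infeasible or unbounded. It only fixes variables and solves linear programs (LPs). Its running time remains subexponential when $\Delta$ grows like a small power of $n$.

Theorem~\ref{thm:main} does not settle Shevchenko's conjecture. Our constant $\eps=\eps_0/2$ is very small, and we have not tried to optimize it. For IPs in inequality form, $n$ also counts the slack variables; see Section~\ref{sec:other}.

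The proof of Lemma~\ref{lem:absorption} assumes that (a) fails and has three parts. First, the effect of changing a fractional coordinate can then be spread thinly over many other coordinates. This lets us round all but $K^{\O(1)}$ coordinates of a solution while keeping it feasible (Section~\ref{sec:rounding}). The remaining error lies in a fixed lattice of rank $K^{\O(1)}$. Second, short nonnegative integer vectors reach all the residues of this lattice that we need (Section~\ref{sec:residues}). Third, these vectors can be combined into a single set $R$ that cancels every possible error (Section~\ref{sec:absorber}).

\subsection*{Related work}

The algorithm for $\Delta=2$ by Artmann, Weismantel, and Zenklusen~\cite{AWZ} combines a theorem of Veselov and Chirkov~\cite{VC} with Seymour's decomposition of totally unimodular matrices. For larger fixed $\Delta$, polynomial time is known under additional assumptions on the matrix. These include having no vanishing maximal subdeterminant~\cite{Artmann}, having two nonzeros per row or per column~\cite{FJWY} (see also~\cite{Kober}), and being a transposed network matrix up to constantly many rows and columns~\cite{Aprile}. For strictly $\Delta$-modular IPs with $\Delta\le4$, feasibility can be decided in randomized polynomial time~\cite{NSZ,NNSZ}. Fiorini et al.~\cite{Fiorini26} treat the natural formulations of a number of graph problems. Many of these results rely on graph minors or on Seymour's decomposition. Our proof uses neither.

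Without additional assumptions, the known bounds are exponential in the number of equations~\cite{Gribanov} or in the number of variables. For the latter, Luo~\cite{Luo} recently improved the bound $(\log n)^{\O(n)}$ of Reis and Rothvoss~\cite{RR} to $2^{\O(n)}$, and reports concurrent randomized algorithms by Letwin, Reis, and Rothvoss.

Several of our ingredients have precedents. Reserving a small structure that later repairs any leftover is the absorption method of extremal combinatorics~\cite{RRS}. Rounding by moves in a kernel goes back to Beck and Fiala~\cite{BF}, and projected Gaussian moves are used by Lovett and Meka~\cite{LM}. The decrease of subdeterminants on a face appears in work on proximity~\cite{CKPW}. Fixing variables of large reduced cost is the principle of Tardos' algorithm~\cite{Tardos}. Maximal families with distinct subset sums and stabilizers of sumsets are standard tools of additive combinatorics~\cite{TV}.

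\section{Preliminaries}

Until Section~\ref{sec:algorithm}, $X$ is a family of at most $n$ rational vectors with $\delta(X)\le\Delta$, and $Ax=\sum_ex_ea_e$. A subset of $X$ is again a family. Vectors indexed by a subset are extended by zeros. The family $X/F$ has the same index set as $X$, with all vectors taken modulo $\R F$. A set $Y$ is \emph{saturated} if $i(Y)=1$. It is then saturated in every subfamily that contains it. We write $\fr(z)$ for the set of fractional coordinates of $z$, and $\row X$ for the orthogonal complement of $\ker X$.

A \emph{circuit} is a primitive integer vector of minimal support in $\ker X$. A \emph{cocircuit} is such a vector in $\row X$. Every vector of $\ker X$ is a nonnegative combination of circuits whose nonzero entries agree with it in sign. We call this a \emph{conformal decomposition}. The same holds for $\row X$ and cocircuits.

The next three lemmas are elementary and are proved in Appendix~\ref{app}.

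\begin{lemma}\label{lem:basic}
The maximum defining $\delta(X)$ is attained by a basis of $X$. Moreover, the following hold for every $Y\subseteq X$.
\begin{enumerate}
\item[(a)] $\delta(Y)\,i(Y)\le\delta(X)$ and $\delta(X/Y)\,i(Y)\le\delta(X)$. If $\delta(Y)=\delta(X)$, then every superset of $Y$ is saturated and $\delta(X/Y)=1$.
\item[(b)] Circuits and cocircuits have entries of absolute value at most $\Delta$. If all subsets of the support of a circuit are saturated, its entries lie in $\{0,\pm1\}$. If $Y$ is linearly independent, $h\in\R^Y$, $g\in\R^X$ and $Ah=Ag$, then $\|h\|_\infty\le\Delta\|g\|_1$.
\item[(c)] If $Az\in\Z X$ and $\fr(z)$ is independent, then $i(\fr(z))\cdot z$ is integral.
\item[(d)] If $Y$ is independent and $k\ge1$, there is an independent set $F\supseteq Y$ with $|F|\le|Y|+k\log_2\Delta$ such that all sets of at most $k$ elements are saturated in $X/F$.
\end{enumerate}
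\end{lemma}

For $0<\eta\le\frac12$, call $E\subseteq X$ \emph{$\eta$-deep} if $\ker E$ contains a point of $[\eta,\frac12]^E$. We call it a \emph{deep point} of $E$.

\begin{lemma}\label{lem:deep}
If $E$ is not $\eta$-deep, there are $S,T\subseteq E$ with $|S|<2\eta\Delta|T|$ and $T\cap(E\ominus S)=\emptyset$. Hence, for every $E$, there is a set $S$ with $|S|\le2\eta\Delta n$ such that $E\ominus S$ is $\eta$-deep.
\end{lemma}

\begin{lemma}\label{lem:spread}
Let $k>0$, $E\subseteq X$ and $U=\bigcap_{|S|\le k}\R(E\setminus S)$.
\begin{enumerate}
\item[(a)] If $g\in\R^X$ and $Ag\in U$, then $Ag=Aw$ for some $w\in\R^E$ with $\|w\|_\infty\le\Delta\|g\|_1/k$. If $E$ is $\eta$-deep, we can instead have $w\ge0$ and $\|w\|_\infty\le\Delta\|g\|_1/(\eta k)$.
\item[(b)] $\dim U\le(\Delta n/k)^2$.
\end{enumerate}
\end{lemma}

\section{Rounding all but few coordinates}\label{sec:rounding}

Call $E\subseteq X$ \emph{$k$-robust} in $X$ if the following holds for all $z\in\ker X$ and $y\in\row X$: if $\supp y$ contains exactly one element of $\fr(z)$, then it contains more than $k$ elements of $E\setminus\fr(z)$.

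\begin{lemma}\label{lem:robust}
If $\delta(E\setminus S)=\delta(X)$ whenever $|S|\le k$, then $E$ is $k$-robust.
\end{lemma}

\begin{proof}
Let $J=\fr(z)$ and $J\cap\supp y=\{j\}$. Suppose that $S=(E\setminus J)\cap\supp y$ has at most $k$ elements. Then $Y=J\cup(E\setminus S)$ is saturated by Lemma~\ref{lem:basic}(a). Since $Az_J\in\Z X\cap\R Y$, we have $Az_J=Ah$ for some $h\in\Z^Y$. Now $0=y^\top(z_J-h)=y_j(z_j-h_j)$, which contradicts $z_j\notin\Z$.
\end{proof}

We measure the distance from integrality by
\[
\Phi(z)=\sum_e(z_e-\lfloor z_e\rfloor)(\lceil z_e\rceil-z_e).
\]
Each summand is $1$-Lipschitz and at most $\frac14$. Between consecutive integers it is a quadratic with leading coefficient $-1$.

\begin{lemma}\label{lem:round}
Let $G\ge\max\{100,\Delta,\ln n\}$ and let $E$ be $(n/G)$-robust. Let $Q=\{z\in\ker X:l\le z\le u\}$ for integer vectors $l,u$ with $\|u-l\|_\infty\le3$. Suppose that some $\bar x\in Q$ satisfies $l_e+1/G\le\bar x_e\le u_e-1/G$ for all $e\in E$.
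\begin{enumerate}
\item[(a)] Let $v\in\Z^X$, $\mu\in\{0,1\}$, and let $c$ satisfy $c^\top(\bar x-z)\le Gn$ for all $z\in Q$. If $z$ minimizes $\Phi(z)+c^\top z+\mu\|z-v\|_1$ over $Q$, then $\fr(z)$ is independent and has at most $G^{40}$ elements.
\item[(b)] If all sets of at most $G^{40}$ elements are saturated, then for all $x\in Q$ and $v\in\Z^X$ there is an integer point $z\in Q$ with $\|z-x\|_1\le3\|x-v\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $J=\fr(z)$, and assume $J\neq\emptyset$. Near $z$, the objective is strictly concave in the coordinates $J$. So no nonzero kernel vector is supported on $J$, that is, $J$ is independent. By Lemma~\ref{lem:basic}(c), each $z_j$ with $j\in J$ is at distance at least $1/\Delta$ from $\Z$.

We claim that every $w\in\ker X$ supported on $J\cup E$ satisfies
\begin{equation}\label{eq:local}
\|w_J\|_2^2\le G^5n\,\|w_{E\setminus J}\|_\infty\|w\|_\infty .
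\end{equation}
Scale $w$ so that $\|w\|_\infty=1$. Put $\tau=\|w_{E\setminus J}\|_\infty$, $\sigma=1/(8\Delta G)$ and $\theta=\sigma\tau G\le1/(8\Delta)$, and consider the two points $z+\theta(\bar x-z)\pm\sigma w$. The coordinates in $J$ move by less than $1/\Delta$. On $E\setminus J$, the move towards $\bar x$ leaves a distance of at least $\theta/G=\sigma\tau$ to both bounds. Thus both points lie in $Q$. Their average objective value exceeds that of $z$ by at most
\[
\theta Gn+6\theta n+2\sigma\tau n-\sigma^2\|w_J\|_2^2 .
\]
This quantity is therefore nonnegative. Hence $\|w_J\|_2^2\le8\Delta G^2(G+8)n\tau$, which gives \eqref{eq:local}.

Let $j\in J$. By robustness, in $X/(J\setminus\{j\})$ the vector $a_j$ is spanned by $E\setminus J$, even after any $n/G$ elements are removed. Lemma~\ref{lem:spread}(a) gives $w^j\in\ker X$, supported on $J\cup E$, with $w^j_j=1$ and $\|w^j_{E\setminus J}\|_\infty\le G^2/n$. By Lemma~\ref{lem:basic}(b), $\|w^j\|_\infty\le G^3$. So \eqref{eq:local} gives $\|w^j_J\|_2^2\le G^{10}$.

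Let $N$ be the $J\times J$ matrix with columns $w^j_J$. It has trace $|J|$, and its Frobenius norm satisfies $\|N\|_F^2\le G^{10}|J|$. At most $|J|/(4G^{10})$ of its rows have Euclidean norm above $2G^{10}$. Let $P$ be the orthogonal projection onto the orthogonal complement of these rows. By Cauchy--Schwarz,
\[
\operatorname{tr}(NP)\ge|J|-\|N\|_F\|I-P\|_F\ge|J|/2,
\qquad\text{and so}\qquad \|NP\|_F^2\ge|J|/4 .
\]
Let $\xi\in\R^J$ be a standard Gaussian vector and $w=\sum_j(P\xi)_jw^j$. Then $\mathbb E\|w_J\|_2^2\ge|J|/4$. The coordinates of $w$ in $E\setminus J$ have variance at most $G^4|J|/n^2$, and all coordinates have variance at most $4G^{20}$. Among at most $n$ centered Gaussians of variance at most $s^2$, the largest square has expectation at most $4\ln(2n)s^2\le G^2s^2$. We take expectations in \eqref{eq:local} and apply Cauchy--Schwarz to get
\[
|J|/4\le G^5n\cdot\frac{G^3\sqrt{|J|}}n\cdot2G^{11}.
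\]
Hence $|J|\le64G^{38}\le G^{40}$.

(b) Apply (a) with $c=0$ and $\mu=1$. The minimizer $z$ is integral by Lemma~\ref{lem:basic}(c), and $\|z-v\|_1\le\Phi(x)+\|x-v\|_1\le2\|x-v\|_1$.
\end{proof}

\section{Residues of short nonnegative vectors}\label{sec:residues}

We now consider a linear function that is bounded on circuits. We show that either a short nonnegative integer vector gives it a fractional value, or fixing few variables makes it integral.

\begin{proposition}\label{prop:residue}
Let $B\ge G\ge\max\{100,\Delta,\ln n\}$ and $n\ge G^{16}$. Suppose that all subsets of $X$ with at most $G^{640}$ elements are saturated. Let $\ell$ be a linear function on $\ker X$ with $|\ell(C)|\le B$ for all circuits $C$. Suppose that $q\ell$ is integral on $\ker X\cap\Z^X$ for some positive integer $q\le\Delta$. Call $g\in\ker X\cap\Z^X$ \emph{odd} if $\ell(g)\notin\Z$. Then one of the following holds.
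\begin{enumerate}
\item[(i)] There is an odd $g\ge0$ with $\|g\|_1\le B^{1100}$, or an odd $g\in\{0,1\}^X$ with $\|g\|_1\le B^{39}\sqrt n$.
\item[(ii)] There is a set $S$ with $|S|\le n/G$ such that no odd vector is supported on $X\ominus S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (i) fails. Put $\eta=G^{-3}$. A \emph{cover} is a nonnegative circuit of $\ell_1$-norm at most $B^{24}$. No cover is odd. Let $X_0$ be the union of the supports of the covers.

\paragraph{Step 1: preparation.}
We repeatedly replace $X$ by $X\ominus S$ and recompute $X_0$, until
\begin{equation}\label{eq:prepared}
X\text{ and }X_0\text{ are $\eta$-deep, and }\delta(X_0\setminus S)=\delta(X_0)\text{ whenever }|S|\le\eta n.
\end{equation}
If $X$ or $X_0$ is not $\eta$-deep, we take $S$ and $T$ from Lemma~\ref{lem:deep}. The set $T$ then leaves $X$ or $X_0$, respectively, for good. If the last condition fails, we take a violating set $S$, and $\delta(X_0)$ decreases. The union $S_0$ of all sets used has size at most $5\eta\Delta n\le5n/G^2$. From now on, $X$ is the resulting family. By Lemma~\ref{lem:robust}, $X_0$ is $\eta n$-robust in $X_0$.

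Say that $y$ \emph{represents} $\ell$ on a family if $\ell(x)=y^\top x$ on the kernel of that family. We will use the following observation.
\begin{itemize}
\item[($*$)] If the elements on which $y$ is integral span the family, then every fractional entry of $y$ is at distance at least $\Delta^{-2}$ from $\Z$.
\end{itemize}
Indeed, each fractional element $e$ lies in a circuit $C$ with no other fractional element, and then $qC_ey_e\in\Z$.

\paragraph{Step 2: on the support of a suitable representative, $X_0$ approximates $X$.}
Let $\hat x$ minimize $\ell$ over $\ker X\cap[0,1]^X$, and let $y$ be the reduced costs of an optimal basis. Then $y$ represents $\ell$, vanishes on a basis, and satisfies $y_e(x_e-\hat x_e)\ge0$ for all $x\in[0,1]^X$ and all $e$. Put $Y=\supp y$. By ($*$), $|y_e|\ge\Delta^{-2}$ on $Y$. We claim that
\begin{equation}\label{eq:approx}
\text{for every }x\in\ker X\cap[0,1]^X\text{ some }x'\in\ker X_0\cap[0,1]^{X_0}\text{ has }\|(x-x')_Y\|_1\le n/B^7.
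\end{equation}

Call a circuit \emph{long} if its $\ell_1$-norm exceeds $B^{11}$. In a conformal decomposition of a vector in $[-1,1]^X$, the coefficients of the long circuits sum to at most $n/B^{11}$. These circuits therefore contribute at most $n/B^{10}$ to $\ell$, in absolute value.

Drop the long circuits from a conformal decomposition of $\hat x$, and call the result $\tilde x$. Decompose $x-\tilde x$ conformally, let $v$ be the part formed by the long circuits, and put $x'=x-v$. Coordinatewise, $x'$ lies between $\tilde x$ and $x$.

The vector $x'$ is supported on $X_0$. This is clear for $\tilde x$. Let $C$ be one of the remaining circuits of $x-\tilde x$. Each negative entry of $C$ lies in $\supp\tilde x$, and hence in a nonnegative circuit that is not long. Adding large multiples of these circuits to $C$ gives a nonnegative kernel vector that is positive on $\supp C$ and has at most $2B^{22}$ nonzero entries. All circuits in its conformal decomposition are covers, so $\supp C\subseteq X_0$.

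It remains to bound $v_Y$. We have $y_e(x_e-\tilde x_e)\ge-y_e(\tilde x_e-\hat x_e)$, and $v_e$ lies between $0$ and $x_e-\tilde x_e$. So the negative part of $y_ev_e$ is at most $y_e(\tilde x_e-\hat x_e)$. Therefore
\[
\sum_e|y_ev_e|\le\ell(v)+2\bigl(\ell(\tilde x)-\ell(\hat x)\bigr)\le3n/B^{10},
\]
and \eqref{eq:approx} follows. Applying it to a deep point of $X$ gives $|Y\setminus X_0|\le n/G^4$.

\paragraph{Step 3: making the representative as integral as possible on $X_0$.}
Among all $y'\in y_{X_0}+\row X_0$, choose one that minimizes
\[
\Phi(y')+G^7\sum_{e\in X_0}\operatorname{dist}\bigl(y'_e,[\lfloor y_e\rfloor,\lceil y_e\rceil]\bigr),
\]
and put $I=\fr(y')$. The minimum is at most $n$. By strict concavity, no nonzero vector of $\row X_0$ is supported on $I$. Hence $X_0\setminus I$ spans $X_0$, and ($*$) applies to $y'$. For a cocircuit $r$ of $X_0$, comparing $y'$ with $y'\pm r/\Delta^3$ gives $\Delta^{-6}\|r_I\|_2^2\le(1+G^7)\Delta^{-3}\|r_{X_0\setminus I}\|_1$. Since cocircuits are integral, conformal decomposition yields
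\begin{equation}\label{eq:route}
\|r_I\|_1\le G^{11}\|r_{X_0\setminus I}\|_1\qquad\text{for all }r\in\row X_0 .
\end{equation}

\paragraph{Step 4: if $|I|\le n/G^4$, then (ii) holds.}
Write $y'=y_{X_0}+w^1+w^2$, where $y_e+w^1_e$ is the point of $[\lfloor y_e\rfloor,\lceil y_e\rceil]$ closest to $y'_e$. Then $w^1$ is supported on $Y\cap X_0$, $\|w^1\|_\infty\le1$ and $\|w^2\|_1\le n/G^7$.

Let $v\in\ker X$ with $\|v\|_\infty\le\eta$, and let $x^0$ be a deep point of $X$. Apply \eqref{eq:approx} to $x^0+v$ and to $x^0$, and subtract. This gives $v'\in\ker X_0$ with $\|v'\|_\infty\le1$ and $\|(v-v')_Y\|_1\le2n/B^7$. Since $w^1+w^2$ is orthogonal to $v'$,
\[
(w^1)^\top v=(w^1)^\top(v-v')-(w^2)^\top v'\le3n/G^7 .
\]
By LP duality, there is a vector $\zeta$ with $w^1-\zeta\in\row X$ and $\|\zeta\|_1\le3n/G^4$. So $y+w^1-\zeta$ represents $\ell$ on $X$, and
\[
\Phi(y+w^1-\zeta)\le|I|+|Y\setminus X_0|+\|\zeta\|_1\le5n/G^4 .
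\]
Let $y''$ minimize $\Phi$ among the representatives that lie between the floor and the ceiling of this vector. As in Step~3, ($*$) applies to $y''$. Hence $|\fr(y'')|\le2\Delta^2\Phi(y'')\le10n/G^2$. The support of every odd vector meets $\fr(y'')$, so (ii) holds with $S=S_0\cup\fr(y'')$.

It remains to derive a contradiction from $|I|>n/G^4$.

\paragraph{Step 5: a short odd vector on $X_0$.}
By \eqref{eq:route} and LP duality, every $\sigma\in\{\pm1\}^I$ extends to a vector of $\ker X_0$ with entries of absolute value at most $G^{11}$. The extension of least Euclidean norm depends linearly on $\sigma$. Averaging over $\sigma$ shows that the squared norms of the extensions of the unit vectors sum to at most $G^{22}n$. So some $x\in\ker X_0$, with $x_I$ a unit vector, has $\|x\|_2\le G^{13}$ and thus $\|x\|_1\le G^{13}\sqrt n$.

The set $X_0\setminus I$ is $(n/G^{16})$-robust in $X_0$. It suffices to check the definition for cocircuits $r$. If $\supp r$ contains exactly one element of $\fr(z)$, then $|\supp r|>\eta n$ by Step~1. By \eqref{eq:route}, $|\supp r|\le2G^{12}|\supp r\setminus I|$. So more than $n/(2G^{15})-1\ge n/G^{16}$ elements of $\supp r$ lie outside $I\cup\fr(z)$.

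Apply Lemma~\ref{lem:round}(b) to $X_0$ with parameter $G^{16}$, $E=X_0\setminus I$, $\bar x=x$ and $v=0$. As bounds, fix the coordinates in $I$ and use $\lfloor x_e\rfloor-1$ and $\lceil x_e\rceil+1$ elsewhere. We obtain an integer vector $g\in\ker X_0$ with $g_I=x_I$ and $\|g\|_1\le4G^{13}\sqrt n$. It is odd because $\ell(g)=(y')^\top g$. After adding one cover for each unit of its negative part, we have an odd $g\ge0$ on $X_0$ with $\|g\|_1\le B^{38}\sqrt n$.

\paragraph{Step 6: reducing its entries.}
Let $g\ge0$ be an odd vector on $X_0$ with $\|g\|_\infty\ge2$ and $\|g\|_1>B^{1100}$. We claim that there is an odd $g'\ge0$ on $X_0$ such that
\begin{equation}\label{eq:descent}
\|g'\|_1\le\tfrac78\|g\|_1,\qquad\text{or else}\qquad
\|g'\|_\infty\le\tfrac23\|g\|_\infty\ \text{ and }\ \|g'\|_1\le(1+B^{-24})\|g\|_1 .
\end{equation}

Let $Z=\supp g$ and $Q=\{z\in\ker X_0:\lfloor g/3\rfloor\le z\le\lfloor g/3\rfloor+1\}$. Let $\bar x=g/3+x^0/2$, where $x^0$ is a deep point of $X_0$. All coordinates of $\bar x$ are at distance at least $G^{-4}$ from their bounds. Put $c_e=-2$ on $Z$ and $c_e=2B^{24}$ on $X_0\setminus Z$.

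Lemma~\ref{lem:round}(a), with parameter $B^{25}$, $E=X_0$ and $\mu=0$, gives a point of $Q$ with at most $B^{1000}$ fractional coordinates. Its $c$-value is at most $\Phi(g/3)+c^\top g/3\le-\|g\|_1/3$. Lemma~\ref{lem:round}(b), with parameter $G^4$, gives an integer point $z\in Q$ within $\ell_1$-distance $3B^{1000}$ of it. Thus $c^\top z\le-\|g\|_1/4$, that is,
\[
\|z_Z\|_1-B^{24}\|z_{X_0\setminus Z}\|_1\ge\|g\|_1/8 .
\]
Also $z_Z\le g_Z$ and $\|z\|_\infty\le\lfloor\|g\|_\infty/3\rfloor+1\le\frac23\|g\|_\infty$. If $z$ is odd, then $g'=z$ satisfies the second alternative in \eqref{eq:descent}. Otherwise $g-z$ is odd, and its negative part is $z_{X_0\setminus Z}$. Adding one cover for each unit of this part gives a vector $g'$ that satisfies the first alternative.

Now iterate \eqref{eq:descent}, starting from the vector of Step~5. Consider a run of consecutive steps of the second kind that starts at norm at most $B^{38}\sqrt n$. Its length is at most $\log_{3/2}(B^{38}\sqrt n)\le B^2$, so it increases the $\ell_1$-norm by a factor below $1.1$. Since $1.1\cdot\frac78<1$, the norm stays below $B^{39}\sqrt n$ and the iteration stops. Its last vector satisfies (i), a contradiction.
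\end{proof}

\section{Absorbing the rounding error}\label{sec:absorber}

We can now prove the structural result.

\absorption*

\begin{proof}
Assume that (a) fails, so that
\begin{equation}\label{eq:N}
\delta(L\ominus S)=\delta(X)\qquad\text{whenever }|S|\le n/K .
\end{equation}
Put $K_1=K^{2000}$ and $K_{i+1}=K_i^{2000}$. By the choice of $\eps_0$, we have $n\ge K_5^{20}$. We use throughout that $(L\ominus S)\ominus S'=L\ominus(S\cup S')$.

\paragraph{Step 1: the possible errors.}
Let
\[
U=\bigcap_{|S|\le n/K_1}\R(L\ominus S).
\]
By Lemma~\ref{lem:spread}(b), $\dim U\le\Delta^2K_1^2$. A \emph{target} is a vector of $U\cap\Z X$ of the form $Ag$, where $g\in[-1,1]^X$ has at most $K^{160}$ nonzero entries. Some set of at most $K^{160}\dim U$ elements spans all targets. By Lemma~\ref{lem:basic}(d), there are independent sets $F\subseteq F'$ such that
\begin{itemize}
\item $|F|\le K_2$, all targets lie in $\R F$, and all sets of at most $K_1^{1280}$ elements are saturated in $X/F$;
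\item $|F'|\le KK_4$, and all sets of at most $K_4$ elements are saturated in $X/F'$.
\end{itemize}

Start with $E=L\ominus\emptyset$. As long as some set $S$ with $|S|\le n/K_3$ makes $\R F\cap\R(E\ominus S)$ smaller than $\R F\cap\R E$, replace $E$ by $E\ominus S$. Then do the same with $F'$ and $n/K_5$ in place of $F$ and $n/K_3$. The two phases use at most $|F|n/K_3$ and $|F'|n/K_5\le n/(2K_3)$ elements, respectively. We end with $E=L\ominus S_0$, where $|S_0|\le n/K_2$, and
\begin{align}
V:=\R F\cap\R E&\subseteq\R(E\ominus S)&&\text{whenever }|S|\le n/(2K_3),\label{eq:V}\\
\R F'\cap\R E&\subseteq\R(E\ominus S)&&\text{whenever }|S|\le n/K_5.\label{eq:V'}
\end{align}
All targets lie in $V$. In Steps 2--5 we construct a set $R\subseteq E$ with $|R|\le K_5\sqrt n\le n/K_5^9$ and a vector $\beta\in\{0,1\}^R$ with $A\beta\in\R F'$, such that
\begin{equation}\label{eq:absorb}
\text{for every target $t$ there is }\beta^t\in\{0,1\}^R\text{ with }A\beta^t=A\beta+t .
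\end{equation}

\paragraph{Step 2: copies of small vectors.}
A \emph{piece} is a nonzero vector $h\in\{0,1\}^E$ with $\|h\|_1\le K_4$ and $Ah\in\R F'$. Put $M=2K_4^4\lceil\sqrt n\rceil$. Choose collections $\mathcal P_1,\dots,\mathcal P_M$ of pieces one after another, so that all chosen pieces have disjoint supports. Each $\mathcal P_i$ is inclusion-maximal subject to this and to the condition that the vectors $Ah$, $h\in\mathcal P_i$, have pairwise distinct subset sums.

In the basis $F'$, such a subset sum has coordinates that are multiples of $1/i(F')$ and at most $\Delta n$ in absolute value. Hence $|\mathcal P_i|\le|F'|\log_2(2\Delta^2n+1)\le K_4^2$. The union $R_0$ of the supports of all chosen pieces has size at most $K_4^8\sqrt n$.

Let $h$ be a piece that avoids $R_0$. By maximality, for every $i$ there are sums $\sigma,\sigma'$ of subcollections of $\mathcal P_i$ with
\begin{equation}\label{eq:switch}
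A\sigma'-A\sigma=Ah .
\end{equation}

\paragraph{Step 3: a small set that spans $V$.}
By Lemma~\ref{lem:deep}, there is a $K_3^{-2}$-deep set $E'=E\ominus S$ with $R_0\subseteq S$ and $|S|\le n/(4K_3)$. By \eqref{eq:V}, $E'$ spans $V$ even after any $n/(4K_3)$ elements are removed.

Order $F$ as $f_1,f_2,\dots$ and put $F_i=\{f_1,\dots,f_i\}$. Consider an index $i$ with $V\cap\R F_i\ne V\cap\R F_{i-1}$. Lemma~\ref{lem:spread}(a), applied in $X/F_{i-1}$, gives $w\in\R_{\ge0}^{E'}$ with $Aw\in a_{f_i}+\R F_{i-1}$ and $\|w\|_1\le4\Delta K_3^3$. We may take $w$ to be a basic solution of least $\ell_1$-norm. By Lemma~\ref{lem:basic}(c), multiplying it by a suitable positive integer at most $\Delta$ gives an integer vector $p^i$.

The vectors $Ap^i$ lie in $\R F\cap\R E=V$. They are independent and there are $\dim V$ of them. So $p=\sum_ip^i$ is a nonnegative integer vector that avoids $R_0$ and satisfies $Ap\in\R F$ and $\|p\|_1\le K_3^4$, and its support spans $V$. Let $D$ be a basis of $\supp p$ in $X$. The group
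\[
\Gamma=(V\cap\Z X)/(V\cap\Z D)
\]
has order $q\le i(D)\le\Delta$.

\paragraph{Step 4: reaching the classes of the targets in $\Gamma$.}
We construct nonnegative integer vectors $g_1,g_2,\dots$ with disjoint supports in $E\setminus R_0$ and with $Ag_i\in V$. Each of them has $\|g_i\|_1\le K_4$, or is a $0/1$ vector with $\|g_i\|_1\le K_4\sqrt n$.

Let $R$ be the union of $R_0$ and the supports of the vectors found so far. Let $\Sigma\subseteq\Gamma$ be the set of subset sums of the classes of the $Ag_i$, and let $H=\{\gamma\in\Gamma:\Sigma+\gamma=\Sigma\}$. As long as the class of some target $t$ lies outside $H$, we find a new vector whose class lies outside $H$. This enlarges $\Sigma$. Hence there are fewer than $\Delta$ vectors in total, and $|R|\le K_5\sqrt n$ throughout.

To find the new vector, choose a homomorphism $\Gamma\to\frac1q\Z/\Z$ that vanishes on $H$ but not on $t$. Lift it to a homomorphism $V\cap\Z X\to\frac1q\Z$. The lattice $V\cap\Z X$ is a direct summand of $\R F\cap\Z X$. So the lift extends to a linear function $\varphi$ on $\R F$ that maps $\R F\cap\Z X$ into $\frac1q\Z$. Each coordinate function of the basis $F$, multiplied by $i(F)$, is integral on $\R F\cap\Z X$. By subtracting integer multiples of these functions, we may assume that $|\varphi(a_f)|\le\Delta$ for $f\in F$.

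Let $X'$ be the subfamily $E\setminus R$ of $X/F$, and put $\ell(x)=\varphi(Ax)$ for $x\in\ker X'$. If $C$ is a circuit of $X'$ and $e\in\supp C$, then $(\supp C\setminus\{e\})\cup F$ is independent and spans $C_ea_e$. By Lemma~\ref{lem:basic}(b), the coordinates of $AC$ in the basis $F$ are at most $\Delta^2$ in absolute value. Hence $|\ell(C)|\le\Delta^3K_2\le K_3$.

Apply Proposition~\ref{prop:residue} to $X'$ with $G=K_1^2$ and $B=K_3$. Suppose that (ii) holds with a set $S$. Then no odd vector is supported on $E''=L\ominus(S_0\cup R\cup S)$, because $E''\subseteq X'\ominus S$. On the other hand, $|S_0\cup R\cup S|\le n/K_1$. So $t\in U\subseteq\R E''$, and $E''$ is saturated in $X$ by \eqref{eq:N}. Thus $t=Ag$ for some $g\in\Z^{E''}$. This vector lies in $\ker X'$ and is odd, a contradiction. So (i) holds and supplies the new vector.

At the end, the class of every target lies in $H$. Also $H\subseteq\Sigma$, because $0\in\Sigma$.

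\paragraph{Step 5: the absorber.}
Regard $\supp p$ as a subfamily of $X/F'$, and fix a basis of it. For each nonbasic element $e$, let $C^e$ be its fundamental circuit, with $C^e_e>0$. By the choice of $F'$ and Lemma~\ref{lem:basic}(b), all circuits of $X/F'$ with at most $K_4$ elements have entries in $\{0,\pm1\}$.

Consider $p$, the vectors $p+C^e$, and those $g_i$ that are not $0/1$ vectors. These are at most $K_4$ nonnegative integer vectors in $\ker(X/F')$. Each has $\ell_1$-norm at most $K_4$ and avoids $R_0$. By repeatedly subtracting a nonnegative circuit, write each of them as a sum of pieces. Let $h_1,h_2,\dots$ list these pieces with repetitions. There are at most $K_4^2$ of them.

Let $t$ be a target. By Step~4, $t$ is a subset sum of the $Ag_i$ plus a vector $Av$ with $v\in\Z^D$. Lemma~\ref{lem:basic}(b) gives
\[
\|v\|_1\le K_3^4\,\Delta\,(K^{160}+\Delta K_4\sqrt n)\le K_4^2\sqrt n .
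\]
As $v\in\ker(X/F')$, we have $v=\sum_ev_e\bigl((p+C^e)-p\bigr)$, summed over the nonbasic elements $e$. Therefore
\[
t=\sum_{i\in\mathcal I}Ag_i+\sum_j\alpha_jAh_j ,
\]
where the $g_i$ with $i\in\mathcal I$ are $0/1$ vectors and the $\alpha_j$ are integers with $|\alpha_j|\le K_4^2\sqrt n$.

Independently of $t$, assign $K_4^2\lceil\sqrt n\rceil$ of the collections $\mathcal P_i$ to each of the vectors $Ah_j$ and $-Ah_j$, using no collection twice. By \eqref{eq:switch}, each assigned collection has sums $\sigma,\sigma'$ such that $A\sigma'-A\sigma$ is its assigned vector. Let $\beta$ be the sum of all these vectors $\sigma$. To obtain $\beta^t$, change $\sigma$ to $\sigma'$ in $|\alpha_j|$ of the collections assigned to $\operatorname{sign}(\alpha_j)Ah_j$, for each $j$, and add the $g_i$ with $i\in\mathcal I$. This proves \eqref{eq:absorb}.

\paragraph{Step 6: rounding.}
Let $u$, $c$ and $x$ be as in (b). We first cancel $A\beta$ fractionally. Choose a $K_5^{-2}$-deep set $E\ominus S$ with $R\subseteq S$ and $|S|\le n/(2K_5)$. By \eqref{eq:V'} and Lemma~\ref{lem:spread}(a), there is a vector $w\ge0$ on this set with $Aw=-A\beta$ and
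\[
\|w\|_\infty\le2\Delta K_5^3|R|/n\le K^{-3}.
\]
Next choose a $K^{-3}$-deep set $L'=L\ominus S'$ with $R\subseteq S'$ and $|S'|\le n/(2K)$, and let $x^0$ be a deep point of it. By \eqref{eq:N} and Lemma~\ref{lem:robust}, $L'$ is $n/(2K)$-robust. Put
\[
x'=x/2+\beta+w,\qquad \bar x=x'+x^0/4 .
\]
Let $Q$ consist of all $z\in\ker X$ with $z_R=\beta$ and $\lfloor x_e/2\rfloor\le z_e\le\min\{u_e,\lfloor x_e/2\rfloor+2\}$ for $e\notin R$. Both $x'$ and $\bar x$ lie in $Q$. On $L'$, the point $\bar x$ is at distance at least $K^{-4}$ from the bounds.

Let $m=\min_{z\in Q}c^\top z$ and $\rho=c^\top\bar x-m+n$. Apply Lemma~\ref{lem:round}(a) with $G=K^4$, the robust set $L'$, $\mu=0$ and the cost vector $(K^4n/\rho)\,c$. It gives $z\in Q$ such that $J=\fr(z)$ has at most $K^{160}$ elements. Since $0\le\Phi\le n$,
\[
c^\top z\le m+\rho/K^4=(1-K^{-4})\,m+K^{-4}(c^\top\bar x+n)\le c^\top x'+2n/K^4 .
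\]

The space $\R J\cap U$ is the intersection of $\R J$ with at most $|J|$ of the spaces that define $U$. Let $S^*$ be the union of the corresponding sets, and put $L^*=L\ominus S^*$. Then $\R J\cap\R L^*\subseteq U$ and $|S^*|\le n/K$. By \eqref{eq:N} and Lemma~\ref{lem:basic}(a), $\delta(X/L^*)=1$. Let $z'$ be a vertex that minimizes $c$ over
\[
\{z'\in\ker(X/L^*):\lfloor z\rfloor\le z'\le\lceil z\rceil\}.
\]
It is integral by Lemma~\ref{lem:basic}(c), and it satisfies $c^\top z'\le c^\top z$ and $z'_R=\beta$. The vector $t=-Az'=A(z-z')$ lies in $\Z X\cap\R J\cap\R L^*$, so it is a target.

By \eqref{eq:absorb}, $z'-\beta+\beta^t$ is an integer vector of $\ker X$ between $0$ and $u$. Its cost is at most
\[
\tfrac12c^\top x+2|R|+n/K^3+2n/K^4\le\tfrac12c^\top x+n/(4K).\qedhere
\]
\end{proof}

\section{Algorithm}\label{sec:algorithm}

The algorithm never constructs the sets in Lemma~\ref{lem:absorption}. It enumerates small sets of variables, and the lemma shows that one of the choices makes progress.

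\main*

\begin{proof}
\emph{Preprocessing.}
Solve the LP relaxation. If it is infeasible, so is the IP. If it is unbounded, the IP is unbounded or infeasible, and we decide which by continuing with $c=0$. Remove redundant rows. The columns of $A$ have $\delta\le\Delta$, because $i(D)\le|\det A_D|$ for every basis $D$.

Let $x^*$ be an optimal LP solution. We use the proximity argument of Cook, Gerards, Schrijver, and Tardos~\cite{CGST}. If $z$ is an optimal integer solution and $z-x^*=\sum_{i\le n}\lambda_iC_i$ is a conformal decomposition, then $z-\sum_i\lfloor\lambda_i\rfloor C_i$ is also optimal. It lies within $\ell_\infty$-distance $n\Delta$ of $x^*$. So we may assume that $\|u-l\|_\infty\le2n\Delta$.

Finally, replace $c$ by $Mc+\bigl((2\Delta+1)^e\bigr)_{e=1}^n$, for a sufficiently large integer $M$ of polynomial length. Optimal integer solutions for the new objective are optimal for the old one. No circuit has cost zero, so the LP has a unique optimum for every choice of finite bounds for which it is feasible.

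Put $\eps=\eps_0/2$, $K=\lfloor(2n)^{\eps_0}\rfloor$ and $s=2n/K$. If $K<\max\{100,\Delta,\ln(2n)\}$, then $n$ is bounded by a constant or $\Delta>n^{\eps_0}$. In both cases we can try all $(2n\Delta+1)^n=2^{\O(\Delta n^{1-\eps})}$ integer points. So assume that $K\ge\max\{100,\Delta,\ln(2n)\}$.

\medskip\noindent
\emph{The search.}
A subproblem arises by fixing some variables to integers within their bounds. In a subproblem, we do the following for every set $S$ of at most $s$ variables and every such assignment to $S$.
\begin{enumerate}
\item Solve the LP with $S$ fixed, and skip the assignment if it is infeasible. Let $\hat x$ be the optimum, and record it if it is integral. Let $\bar c=c-A^\top y$ be the reduced costs of an optimal dual solution.
\item Enumerate all sets $H=\{e\notin S:|\bar c_e|>\theta\}$ with $\theta>0$, all sets $T$ of at most $2s$ variables outside $S$, and all assignments to $T$. For each choice, create the subproblem that fixes $S$ and $T$ as assigned and fixes $x_e=\hat x_e$ for $e\in H\setminus T$.
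\end{enumerate}
For $e\in H$, the value $\hat x_e$ is at a bound and hence integral. We process subproblems down to depth $\Delta$ and return the best recorded point. If there is none, we report infeasibility. Each subproblem has $n^{\O(s)}$ children, so we solve $n^{\O(\Delta s)}=2^{\O(\Delta n^{1-\eps})}$ LPs in total.

\medskip\noindent
\emph{Correctness.}
Let $z^*$ be an optimal integer solution. The \emph{level} of a subproblem is $\delta(N)$, where $N$ is the set of columns whose variables are not constant on its LP relaxation. It is an integer between $1$ and $\Delta$. It suffices to show that a subproblem containing $z^*$ either records $z^*$ or has a child of smaller level that contains $z^*$.

For a set $S$ of variables, let $\gamma(S)\ge0$ be $c^\top z^*$ minus the LP optimum of the subproblem with $x_S=z^*_S$. Choose $S$ with $|S|\le s$ so that $\gamma=\gamma(S)$ is as small as possible, and let $\hat x$ and $\bar c$ be as computed for the assignment $z^*_S$. If $\gamma=0$, then $\hat x=z^*$ is recorded. Otherwise, complementary slackness gives
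\[
\gamma=\sum_{e\notin S}|\bar c_e|\,|z^*_e-\hat x_e| .
\]
So $z^*$ and $\hat x$ differ on at most $s$ elements of $H=\{e\notin S:|\bar c_e|>\gamma/s\}$.

Form a family $X$ as follows. For each $e\in N$, take a copy $a_e$ with capacity $u_e-z^*_e$ and a copy $-a_e$ with capacity $z^*_e-l_e$. Omit copies of capacity zero. Each $e\in N$ has at least one copy, so $\delta(X)=\delta(N)$. A point $x$ of the relaxation gives a nonnegative vector of $\ker X$ within the capacities, namely the positive and negative parts of $x-z^*$. Conversely, every such vector gives a point of the relaxation. Give the copy $\pm a_e$ the cost $\pm s\bar c_e/\gamma$, and let $L$ consist of the copies of the variables outside $S\cup H$. The costs on $L$ are at most $1$ in absolute value. We apply Lemma~\ref{lem:absorption} with $2n$ in place of $n$.

Suppose that (b) holds. At most $s$ variables have a copy in $R$. By the minimality of $\gamma$, the LP optimum with these variables fixed to their values in $z^*$ gives a vector $x\in\ker X$ with $x_R=0$ and cost at most $-s$. Then (b) gives an integer vector of cost at most $-s/2+s/4<0$. This contradicts the optimality of $z^*$.

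So (a) holds for some set $S'$ with $|S'|\le s$. Let $T$ consist of the variables outside $S$ that have a copy in $S'$, together with the elements of $H$ on which $z^*$ and $\hat x$ differ. The corresponding child fixes $S\cup H\cup T$ to the values of $z^*$. Every variable that is not constant on its relaxation has a copy in $L\ominus S'$. Its level is therefore at most $\delta(L\ominus S')<\delta(N)$.
\end{proof}

\subsection{Other implications}\label{sec:other}

If $A$ is totally $\Delta$-modular, then $[A,I]$ is $\Delta$-modular. Adding slack variables gives the following.

\begin{corollary}\label{cor:ineq}
If $A\in\Z^{m\times d}$ is totally $\Delta$-modular, then $\max\{c^\top x\mid Ax\le b,\ x\in\Z^d\}$ can be solved in time $2^{\O(\Delta(m+d)^{1-\eps})}$ times a polynomial in the input length.
\end{corollary}

Theorem~\ref{thm:main} also restricts possible hardness proofs. Consider a polynomial-time reduction that turns 3-SAT formulas with $N$ clauses into $N^{o(1)}$-modular IPs \eqref{eq:ip} with $N^{1+o(1)}$ variables. It would yield an algorithm for 3-SAT with running time $2^{\O(N^{1-\eps/2})}$.

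Two extensions are not covered by our proof. The first is a bound in Corollary~\ref{cor:ineq} that is subexponential in $d$ alone. The second concerns systems $Ax\le b$ for which only the $d\times d$ subdeterminants are bounded. These can contain congruence constraints, which need not come from a function that is bounded on circuits as Proposition~\ref{prop:residue} requires.

\section*{AI Statement}
The results and the text of this paper were produced by an AI system.

\appendix
\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Replacing $Y$ by a maximal independent subset does not decrease $i(Y)$. If $Y$ is contained in a basis $D$ of $X$, then $\Z D\cap\R Y=\Z Y$, and so $i(Y)\le i(D)$. Hence a basis attains the maximum.

(a) If a basis $D$ of $Y$ attains $\delta(Y)$, then $i(D)=i(Y)\,\delta(Y)$. If a basis $D'$ of $X/Y$ attains $\delta(X/Y)$, then $\Z(D'\cup Y)\cap\R Y=\Z Y$, and so $i(D'\cup Y)=i(Y)\,\delta(X/Y)$. This gives both inequalities. If $\delta(Y)=\delta(X)$, then every $Y'\supseteq Y$ has $\delta(Y')=\delta(X)$ and thus $i(Y')=1$. Taking $Y'=D'\cup Y$ gives $\delta(X/Y)=1$.

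(b) Let $C$ be a circuit and $e\in\supp C$. Then $|C_e|$ is the order of $a_e$ modulo $\Z(\supp C\setminus\{e\})$, so it divides $i(\supp C\setminus\{e\})$. Let $y$ be a cocircuit with zero set $Z$. Then $X/Z$ is isomorphic to the family of coprime integers $y_e$, so $\|y\|_\infty=\delta(X/Z)\le\Delta$. For the last claim, extend $Y$ to a basis. The coordinates of each nonbasic $a_e$ in this basis are ratios of entries of a circuit, so they are at most $\Delta$ in absolute value.

(c) With $J=\fr(z)$, we have $Az_J\in\Z X\cap\R J$. Hence $i(J)\,Az_J\in\Z J$, and $J$ is independent.

(d) Start with $F=Y$. If a set of at most $k$ elements is not saturated in $X/F$, then neither is a basis of it in $X/F$. Add this basis to $F$. By (a), this at least halves $\delta(X/F)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deep}]
If $\ker E$ misses $[\eta,\frac12]^E$, then some $y\in\row E$ is positive on this box. That is, its positive and negative parts satisfy $\eta\|y^+\|_1>\frac12\|y^-\|_1$. By conformal decomposition, we may take $y$ to be a cocircuit. Then $S=\supp y^-$ and $T=\supp y^+$ satisfy $|S|<2\eta\Delta|T|$. A nonnegative vector of $\ker E$ that vanishes on $S$ also vanishes on $T$. For the second statement, replace $E$ by $E\ominus S$ and repeat. The sets $T$ that occur are nonempty and disjoint.
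\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
(a) Put $\theta=\Delta\|g\|_1/k$. By LP duality, it suffices to show that $y^\top g\le\theta\|y_E\|_1$ for all $y\in\row X$. By conformal decomposition, we may take $y$ to be a cocircuit. If $y^\top g\ne0$, then $y$ has more than $k$ nonzero entries in $E$, because $Ag\in U$. So $y^\top g\le\Delta\|g\|_1\le\theta\|y_E\|_1$. For the nonnegative version, add $\theta/\eta$ times a deep point of $E$ to $w$.

(b) Choose $Y\subseteq X$ with $\R X=U\oplus\R Y$. In $X/Y$, part (a) applies to every unit vector $g$. The resulting vectors form the columns of an $X\times X$ matrix $W$ with entries of absolute value at most $\Delta/k$. It satisfies $W^\top y=y$ for all $y\in\row(X/Y)$, a space of dimension $\dim U$. Hence $\dim U\le\|W\|_F^2\le(\Delta n/k)^2$.
\end{proof}

\end{document}
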